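# An Approximation Algorithm for Computing Time-Optimal Trajectories Without a Safety Margin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial time approximation scheme for kinodynamic motion planning in any fixed dimension. A point with bounded velocity and acceleration must move from rest to rest in a semi-algebraic Lipschitz domain, such as a polygon with holes or the space between disjoint convex polytopes. Our algorithm computes a collision-free trajectory that obeys both bounds exactly and takes at most $1+\varepsilon$ times the optimal time, where the optimum may touch the obstacles. The running time is polynomial in $1/\varepsilon$ and the bit size of the input. Earlier schemes compete only with trajectories that keep a safety margin, and their running times are polynomial in the reciprocal of that margin.

The algorithm carries the Steiner point method of Aleksandrov et al. [3] from positions to pairs of states. Its analysis shows that the sensitivity of a trajectory to its end states is governed by a constant number of its points. The method also applies to arbitrary moving semi-algebraic obstacles, in time polynomial in the logarithm of the reciprocal tolerance.

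## 1 Introduction

### 1.1 Motivation

A body with inertia cannot follow a shortest path at full speed, because it has to stop at every corner. Its fastest route may be much longer and may pass the obstacles on different sides. Canny, Donald, Reif, and Xavier [9, 14] named the problem of finding this route *kinodynamic planning* and gave the first provably good approximation algorithm for it.

Their guarantee is relative to the fastest trajectory that keeps a prescribed distance from the obstacles. Optimal trajectories, however, usually graze obstacles. The same authors raised the version in which contact is allowed, and expected it to be considerably harder. We show that it has a fully polynomial time approximation scheme.

### 1.2 Problem formulation

Let $W\subset\mathbb R^d$ be a compact semi-algebraic set, the *free space*, and let $|\cdot|$ be the Euclidean norm or the maximum norm. A *trajectory* is a map $x$ from a time interval to $\mathbb R^d$ whose velocity $v=x'$ is Lipschitz. Its acceleration is $a=x''$. It is *admissible* if it stays in $W$ and satisfies $|v|\le v_{\max}$ and, almost everywhere, $|a|\le a_{\max}$.

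Given distinct points $x_s,x_g\in W$, let $T^*$ be the least duration of an admissible trajectory from rest at $x_s$ to rest at $x_g$. We seek such a trajectory of duration at most $(1+\varepsilon)T^*$.

### 1.3 Challenges

In a shortest path problem, a tiny cluster of obstacles can be passed at a tiny additive cost. This fails in the presence of inertia. An exponentially small chicane may force the body to stop, and so change the total time by a constant factor. Whether it does can depend on exponentially small changes of the approach line. In three dimensions, the relevant lines form curved families, such as the transversals of three edges.

A second difficulty is that no polynomial bound on the number of pieces of a good trajectory is available to us. We therefore cannot afford a rounding error for each piece.

### 1.4 Previous related work

Canny, Rege, and Reif [10] solved the planar problem exactly for the maximum norm, in exponential time. In three dimensions the exact problem is NP-hard, as a consequence of the hardness of shortest paths [11, 14].

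The approximation algorithm of [9, 14] searches a uniform grid of states. Donald and Xavier [13] improved it, and Reif and Tate [20] treated Euclidean bounds. Reif and Wang [21] introduced a discretization that is coarser away from the obstacles, which is the closest in spirit to ours. All these algorithms need a positive margin. Their worst-case bounds are polynomial in quantities such as the ratio of the size of the domain to the margin, and hence exponential in the bit size. The guarantees for sampling-based planners [19] also assume positive clearance.

Clearance assumptions have been studied in related problems. Backer and Kirkpatrick [5] approximate planar bounded-curvature paths without one, in time that depends on the complexity of a path. For the total path length of several robots without inertia, see [1, 2, 6]. To our knowledge, no polynomial time constant-factor approximation of $T^*$ was known, even for a polygon with holes.

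Our starting point is the discretization of Aleksandrov, Djidjev, Maheshwari, and Sack [3] for weighted shortest paths, which extends [4]. They assign to a point $x$ a radius $r(x)$ that measures how far a path through $x$ can safely be displaced. They then space Steiner points in proportion to $r(x)$. Few points are needed on an edge, because the integral of $1/r$ along it, outside the vertex vicinities, is only logarithmic in $1/\varepsilon$. We construct an analogue of $1/r$ for trajectories.

Three other ideas are borrowed. Proposition 2.1 is modeled on the finiteness principles for Whitney extension and selection problems [8, 15, 16, 17]; we prove the version that we need. Lemma 2.2 bounds a supremum by following a semi-algebraic curve of near-maximizers, a standard device in real geometry (see, e.g., [18]). The recursion on halves of the time interval is that of Savitch [23].

### 1.5 Contributions of this paper

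- We give a fully polynomial time approximation scheme for $T^*$, with no margin, in semi-algebraic Lipschitz domains of any fixed dimension (Theorem 5.3).
- For an arbitrary compact semi-algebraic free space and a margin $m$, we reduce the dependence of the running time on $m$ from a polynomial in $1/m$ to a polynomial in $\log(1/m)$. The same reduction holds for the size of the domain and for the dynamic bounds (Theorem 5.2).
- For moving obstacles, arbitrary end velocities, and a given arrival time, we find a trajectory in polynomial time whenever one exists. It may exceed the dynamic bounds by a factor $1+\varepsilon$ and leave the free space by an exponentially small distance (Theorem 5.1).

The computed trajectory is piecewise quadratic and may have exponentially many pieces. *Computing* it means returning its duration and a data structure of polynomial size that reports $x(t)$, $v(t)$, and $a(t)$ exactly, in polynomial time, for any rational $t$.

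### 1.6 Organization of the paper

Section 2 defines the load of a trajectory and bounds its sensitivity to the end states. Section 3 places the Steiner points. Section 4 shows that tables indexed by them approximate the optimal loads. Section 5 contains the algorithm and the main result, and Section 6 lists open questions. A proposition on convex sets is proved in the Appendix.

## 2 Problem formulation and preliminaries

### 2.1 Model

The dimension $d$ is fixed, and constants may depend on it. Sets are given by Boolean formulas in polynomial inequalities with integer coefficients. Numerical parameters are rational, and $1/\varepsilon\ge2$ is an integer. Let $N$ be the bit size of the input, with degrees counted in unary. We write $\mathrm{poly}$ for a quantity bounded by a polynomial in $N$ and $1/\varepsilon$.

A semi-algebraic set or map in $O(1)$ variables is *succinct* if a quantifier-free description of it can be computed in $\mathrm{poly}$ time. We use the following standard facts of real algebraic geometry in fixed dimension [7, 12].

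**(S1)** An object defined from succinct ones by a first-order formula of polynomial length with $O(1)$ quantified variables is succinct. In $\mathrm{poly}$ time we can test a succinct set for emptiness, find an algebraic point in it, and approximate that point within $2^{-\mathrm{poly}}$.

**(S2)** For a succinct family of sets $X_u$, some succinct map chooses a point in every nonempty $X_u$.

**(S3)** For a succinct family $X_u\subset\mathbb R$, the number of boundary points of $X_u$ is $\mathrm{poly}$, uniformly in $u$. The $i$-th of them is a succinct function of $u$. In particular, for each $u$, polynomially many points cut the domain of a succinct map $s\mapsto f(u,s)$ into intervals on which it is $C^1$ and monotone in every coordinate.

**(S4)** A bounded succinct set lies within distance $2^{\mathrm{poly}}$ of the origin. We can decide in $\mathrm{poly}$ time whether two rational points are connected in it. If they are, it contains a path of length $2^{\mathrm{poly}}$ between them.

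### 2.2 The load function

Until Section 5.2 we study a normalized problem with moving obstacles. The time interval is $[0,1]$, the acceleration bound is $1$, and the velocity bound is $V>0$. The free space is a nonempty compact semi-algebraic set $F\subset\mathbb R\times\mathbb R^d$ in space-time. A tolerance $\delta>0$ is part of the input.

**Definition 2.1.** Put $y(t)=(t,x(t))$. The *load* of a trajectory $x$ is
$$L(x)=\max\Big\{\operatorname{ess\,sup}|a(t)|,\ \ \max\frac{|v(t)|}{V},\ \ \max\frac{\operatorname{dist}(y(t),F)^2}{\delta^2}\Big\},$$
where the distance is Euclidean.

We choose an integer $J\le\mathrm{poly}$ such that
$$2^{-J}\Big(\frac1V+\frac{1+V}{\delta}\Big)\le c_0\eta,\qquad\text{where}\quad\eta=\frac{\varepsilon}{3(J+4)^2}\tag{1}$$
and $c_0>0$ is a sufficiently small constant. We put $B=J+2$.

A *task* is a point $b=(t^-,x^-,v^-,x^+,v^+)\in\mathbb R^{4d+1}$. At *level* $j\in\{0,\dots,J\}$, it asks for a trajectory with state $(x^-,v^-)$ at time $t^-$ and state $(x^+,v^+)$ at time $t^+=t^-+2^{-j}$. Let $A_j(b)$ be the smaller of $3$ and the infimum of the loads of these trajectories. A state $z\in\mathbb R^{2d}$ at the middle time splits $b$ into two tasks of level $j+1$, denoted by $b_z^-$ and $b_z^+$.

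**Lemma 2.1.** *The functions $A_j$ have the following properties.*

*(a) If $A_j(b)<3$, the infimum is attained.*

*(b) $A_j=3$ outside a cube $Q=[-R,R]^{4d+1}$ with $R\le2^{\mathrm{poly}}$.*

*(c) $A_j$ is Lipschitz with constant $2^{\mathrm{poly}}$.*

*(d) For $j<J$, we have $A_j(b)=\min_z\max\{A_{j+1}(b_z^-),A_{j+1}(b_z^+)\}$.*

**Proof:** For (a), apply the Arzelà–Ascoli theorem to the velocities of a minimizing sequence. Property (b) holds because the end states of a trajectory of load below $3$ have speed below $3V$ and lie within $2\delta$ of $F$.

For (c), let $A_j(b)<3$ and $|b-b'|_1\le1$. Shift an optimal trajectory for $b$ in time, and add the cubic polynomial that corrects its end states to those of $b'$. The load grows by at most $2^{\mathrm{poly}}|b-b'|_1$. If $A_j(b)=3$, then $A_j(b')\le A_j(b)$ trivially.

Property (d) follows by cutting and concatenating trajectories. $\Box$

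### 2.3 Sensitivity of a task

We first state the finiteness principle on which the analysis rests. Consider a finite rooted tree with at most $H$ levels, $H\ge2$, and a real vector space $E$ of dimension $D$. The following data are given.

- Each node $\omega$ has a nonempty compact convex set $K_\omega=-K_\omega\subset E$, contained in the set of its parent.
- Each leaf has a family of linear functionals on $E$, called *constraints*. The family may be infinite.
- A vector $p_*\in E$ is fixed.

An *assignment* gives each node a vector $p_\omega\in E$. Its *increment* at $\omega$ is $p_\omega$ minus the vector of the parent, where $p_*$ serves as the parent vector of the root. The assignment *$\lambda$-satisfies* a set of constraints if every increment lies in the corresponding $\lambda K_\omega$, and $|g(p_\omega)|\le\lambda$ for each constraint $g$ of the set, $\omega$ being its leaf.

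**Proposition 2.1.** *There are constants $k_0$ and $c$, depending only on $D$, with the following property. If every set of at most $k_0$ constraints can be $\lambda$-satisfied, then all constraints together can be $H^c\lambda$-satisfied.*

The proof is independent of the rest of the paper and is given in the Appendix. We use the proposition with $D=2d+2$, and we put $k=k_0+2$.

Let $w(r)=\min(r,V)$. Every trajectory of load at most $3$ satisfies
$$|v(t)-v(t')|\le6\,w(|t-t'|).\tag{2}$$
The next definition describes what $k$ points of such a trajectory can look like.

**Definition 2.2.** A *sample* for a task $b$ of level $j$ consists of:

- triples $z_i=(t_i,x_i,v_i)$ for $1\le i\le k$, where $z_1=(t^-,x^-,v^-)$ and $z_2=(t^+,x^+,v^+)$;
- for each $i$, a point $q_i\in F$ nearest to $y_i=(t_i,x_i)$;
- for each ordered pair $(i,l)$, a *scale* $r_{il}\in\{1,2^{-1},\dots,2^{-B}\}$.

We require that the following *ratios*, in which $r=r_{il}$, all have norm at most $6$:
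$$\frac{t_l-t_i}{r},\qquad\frac{v_l-v_i}{w(r)},\qquad\frac{x_l-x_i-(t_l-t_i)v_i}{r\,w(r)},\qquad\frac{v_i}{V},\qquad\frac{|y_i-q_i|_2^2}{\delta^2}.\tag{3}$$

**Definition 2.3.** A *variation* of a sample assigns a rate of change $\dot z_i$ to each $z_i$, and keeps the points $q_i$ and the scales fixed. Its *size* is the largest norm of the resulting derivatives of the ratios (3).

For $\beta\in\mathbb R^{4d+1}$, let $\mu(S,\beta)$ be the least size of a variation of the sample $S$ in which $z_1$ and $z_2$ change according to $\dot b=\beta$. The *sensitivity* of $b$ in direction $\beta$ is
$$M_j(b,\beta)=\sup\{\mu(S,\beta):S\text{ is a sample for }b\},$$
or $0$ if there is no sample.

The least size exists, being the minimum of a seminorm on an affine space. A sample consists of $O(1)$ real numbers, so $M_j$ is succinct by (S1). We have $M_j(b,s\beta)=|s|M_j(b,\beta)$. The variation that moves only $z_1$ and $z_2$ shows that
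$$M_j(b,\beta)\le2^{\mathrm{poly}}|\beta|_1.\tag{4}$$
Although the sensitivity can be exponentially large, its integral is small.

**Lemma 2.2.** *Let $f(u,s)$, $s\in[0,1]$, be a succinct family of curves of tasks, not necessarily continuous. For each $u$, the curve $b(s)=f(u,s)$ satisfies*
$$\int_0^1M_j(b(s),b'(s))\,ds\le\mathrm{poly},$$
*with a bound independent of $u$.*

**Proof:** Wherever the integrand is defined and positive, use (S2) to choose a sample $S(s)$ for $b(s)$ with $\mu(S(s),b'(s))\ge\frac12M_j(b(s),b'(s))$. By (S3), this set of parameters splits into polynomially many points and open intervals such that, on each interval, $S(s)$ is $C^1$, its scales are constant, and every coordinate of every ratio is monotone.

On such an interval, the derivatives $z_i'(s)$ form a variation of $S(s)$ with $\dot b=b'(s)$. The points $q_i(s)$ also move, but this does not affect the derivative of the last ratio. Indeed, the function $s'\mapsto|y_i(s)-q_i(s')|_2^2$ has a minimum at $s'=s$.

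Hence $\mu(S(s),b'(s))$ is at most the sum of the absolute values of the derivatives of all coordinates of the ratios of $S(s)$. There are $O(1)$ coordinates, and each is monotone with values in $[-6,6]$. Each interval therefore contributes $O(1)$ to the integral. $\Box$

The main result of this section says that samples of constant size control whole trajectories.

**Theorem 2.1.** *There is a number $\Gamma=B^{O(1)}$ such that, for all $j$, $b$, and $\beta$,*
$$\limsup_{s\to0}\frac{A_j(b+s\beta)-A_j(b)}{|s|}\le\Gamma\,M_j(b,\beta).$$

**Proof:** We may assume $A_j(b)<3$. Let $x$ be an optimal trajectory on $I=[t^-,t^+]$, and write $M=M_j(b,\beta)$. For each $t\in I$, fix a point $q(t)\in F$ nearest to $y(t)$. We deform $x$ in both space and time, in five steps.

**Step 1: Local motions.** A *motion* is a pair $p=(\theta,\xi)$, where $\theta\in\mathbb R$ and $\xi:\mathbb R\to\mathbb R^d$ is affine. It changes a triple $(t,x,v)$ at the rate $(\theta,\xi(t),\xi')$. Motions form a space $\mathcal P$ of dimension $2d+1$. For $t\in I$ and $r>0$, define the norm
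$$\|p\|_{t,r}=\max\Big\{\frac{|\theta|}{r},\ \frac{|\xi'|}{w(r)},\ \frac{|\xi(t)-\theta v(t)|}{r\,w(r)}\Big\}.$$
It is nonincreasing in $r$. The definition and (2) give
$$\|p\|_{t,r}\le4\|p\|_{t,2r},\qquad\text{and}\qquad\|p\|_{t',r}\le15\|p\|_{t,r}\ \text{ if }|t-t'|\le2r.\tag{5}$$
The effect of $p$ on the last two terms of the load is measured by the seminorm
$$G_t(p)=\max\Big\{\frac{|\xi'|}{V},\ \frac{2\,|\langle y(t)-q(t),(\theta,\xi(t))\rangle|}{\delta^2}\Big\}.$$
If $\|p\|_{t,2^{-B}}\le1$, then $|\xi'|\le V$, $|\theta|\le2^{-B}$, and $|\xi(t)|\le4V2^{-B}$. Since $|y(t)-q(t)|_2\le2\delta$, condition (1) implies
$$G_t(p)\le\|p\|_{t,2^{-B}}.\tag{6}$$
Let $P^-$ and $P^+$ be the motions that change the initial and final triples according to $\dot b=\beta$.

**Step 2: A constant number of times.** Let $t_1=t^-$ and $t_2=t^+$, and take any $t_3,\dots,t_k\in I$. Put $z_i=(t_i,x(t_i),v(t_i))$ and $q_i=q(t_i)$. Let $r_{il}$ be the smallest scale that is at least $|t_l-t_i|$. By (2), this is a sample, so it has a variation of size at most $M$ with $\dot b=\beta$.

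Define motions $p_i$ by $\theta_i=\dot t_i$ and $\xi_i(t)=\dot x_i+(t-t_i)\dot v_i$. The numerators of the first three ratios in (3) have derivatives
$$\theta_l-\theta_i,\qquad\xi_l'-\xi_i',\qquad\xi_l(t_l)-\xi_i(t_l)-(\theta_l-\theta_i)v_i.$$
Replacing $v_i$ by $v_l$ in the last expression changes it by at most $6Mr_{il}w(r_{il})$. Therefore
$$p_1=P^-,\qquad p_2=P^+,\qquad\|p_l-p_i\|_{t_l,r_{il}}\le7M,\qquad G_{t_i}(p_i)\le M.\tag{7}$$

**Step 3: All times.** We build a tree of overlapping intervals. A node of depth $i\le B$ is a sequence of integers $\omega=(n_1,\dots,n_i)$ for which
$$I_\omega=I\cap\bigcap_{l=1}^{i}\big[(n_l-1)2^{-l},(n_l+1)2^{-l}\big]$$
is nonempty. Its parent is obtained by deleting $n_i$. Put $r_\omega=2^{-i}$, so that $I_\omega$ has length at most $2r_\omega$. All leaves have depth $B$.

Let $K_\omega$ be the convex hull of the unit balls of the norms $\|\cdot\|_{t,r_\omega}$ for $t\in I_\omega$. These sets are compact, symmetric, and nested as required. By (5),
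$$\|p\|_{t,r_\omega}\le15\qquad\text{for all }p\in K_\omega\text{ and }t\in I_\omega.\tag{8}$$

We apply Proposition 2.1 in $E=\mathcal P\times\mathbb R$, with the sets $K_\omega\times\{0\}$ and with $p_*=(P^-,1)$. The last coordinate, denoted by $\zeta$, then equals $1$ at every node. A leaf $\omega$ receives two kinds of constraints.

- For each $t\in I_\omega$, it receives all linear functionals of $p$ that are dominated by $G_t$.
- If $t^\pm\in I_\omega$, it receives $g(p-\zeta P^\pm)$ for every linear functional $g$ on $\mathcal P$. Together, these constraints force $p_\omega=P^\pm$.

Any $k_0$ constraints of the first kind involve at most $k_0$ times. Apply Step 2 to these times. If $I_\omega$ contains some $t_i$, assign to $\omega$ the motion $p_i$ with the least such index. Otherwise, let $\omega$ copy the motion of its parent.

A nonzero increment has the form $p_l-p_i$ with $t_l\in I_\omega$ and $r_{il}\le4r_\omega$. By (5) and (7), it lies in $112M\,K_\omega$. If a leaf is assigned $p_i$ and its interval contains $t_l$, then $r_{il}\le2\cdot2^{-B}$, and (5)–(7) give $G_{t_l}(p_i)\le M+28M$. No leaf interval contains both $t^-$ and $t^+$, because $B\ge j+2$. So all constraints of the second kind hold as well.

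Proposition 2.1 now gives motions $p_\omega=(\theta_\omega,\xi_\omega)$ that $\lambda$-satisfy all constraints, with $\lambda=112(B+1)^cM$.

**Step 4: Blending the motions.** Fix a smooth function $\varphi\ge0$, supported in $[-1,1]$, with $\sum_{n\in\mathbb Z}\varphi(t-n)=1$. Put
$$\Phi_\omega(t)=\prod_{l=1}^i\varphi(2^lt-n_l).$$
On $I$, the function $\Phi_\omega$ and its derivatives vanish outside $I_\omega$. The function of an inner node is the sum of those of its children, and the function of the root is $1$. By the product rule, the sums over all nodes of depth $i$ satisfy
$$\sum|\Phi_\omega'|=O(2^i),\qquad\sum|\Phi_\omega''|=O(4^i).\tag{9}$$

Let $(\hat\theta_\omega,\hat\xi_\omega)$ be the increment at $\omega$. Define smooth functions $\Theta$ and $X$ on $I$ by
$$(\Theta,X)=\sum_{\text{leaves}}\Phi_\omega\cdot(\theta_\omega,\xi_\omega)=P^-+\sum_{\text{all nodes}}\Phi_\omega\cdot(\hat\theta_\omega,\hat\xi_\omega).$$
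Writing $e_\omega=\hat\xi_\omega-\hat\theta_\omega v$, we obtain
$$\Theta'=\sum\Phi_\omega'\hat\theta_\omega,\qquad X'-\Theta'v=\sum_{\text{leaves}}\Phi_\omega\xi_\omega'+\sum\Phi_\omega'e_\omega,$$
$$X''-\Theta''v=\sum\big(\Phi_\omega''e_\omega+2\Phi_\omega'\hat\xi_\omega'\big),$$
where unmarked sums run over all nodes. By (8), on $I_\omega$ we have
$$|\hat\theta_\omega|\le15\lambda r_\omega,\qquad|\hat\xi_\omega'|\le15\lambda w(r_\omega),\qquad|e_\omega|\le15\lambda r_\omega w(r_\omega).$$
At the leaves, $|\xi_\omega'|\le\lambda V$. We sum over the $B+1$ depths, using (9), and get
$$|\Theta'|=O(B\lambda),\qquad|X'-\Theta'v|=O(B\lambda V),\qquad|X''-\Theta''v|=O(B\lambda).\tag{10}$$
The value $(\Theta(t),X(t))$ is a convex combination of values of motions with $G_t\le\lambda$. Hence
$$2\,|\langle y-q,(\Theta,X)\rangle|\le\lambda\delta^2.\tag{11}$$
Finally, $(\Theta,X)$ coincides with $P^\pm$ near $t^\pm$, since only leaves whose intervals contain $t^\pm$ contribute there.

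**Step 5: The deformed trajectory.** For small $|s|$, the curve $(t+s\Theta(t),\,x(t)+sX(t))$ is the graph of a trajectory. Put $U=X'-\Theta'v$, which is a Lipschitz function. The new velocity and acceleration are
$$v+\frac{sU}{1+s\Theta'}\qquad\text{and}\qquad a+s\,(X''-\Theta''v-2\Theta'a)+O(s^2).$$
The new squared distance to $F$ is at most
$$|y-q|_2^2+2s\,\langle y-q,(\Theta,X)\rangle+O(s^2).$$
The terms $O(s^2)$ depend on the instance but are uniform in $t$. The new trajectory performs exactly the task $b+s\beta$. By (10) and (11), its load is at most $A_j(b)+O(B\lambda)|s|+O(s^2)$. The theorem follows. $\Box$

## 3 Discretization of the task space

We now place Steiner points in the cube $Q$. Along a curve, we space them in inverse proportion to the sensitivity. Applying this to a family of curves reduces the dimension of the family by one, and we repeat until only points remain.

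**Lemma 3.1.** *For each level $j$, we can compute in $\mathrm{poly}$ time a set $Z_j$ of rational tasks, called Steiner points, and a succinct map $\pi_j:Q\to Z_j$ such that*
$$|A_j(b)-A_j(\pi_j(b))|\le\eta\qquad\text{for all }b\in Q.$$

**Proof:** Put $\eta_0=\eta/(4d+2)$. We prove the following claim by induction on $n\le4d+1$.

*For every succinct map $f:[0,1]^n\to Q$, there is a succinct map $\pi_f:[0,1]^n\to Q$ with polynomially many values such that $|A_j\circ f-A_j\circ\pi_f|\le n\eta_0$.*

For $n=0$, take $\pi_f=f$. For $n>0$, fix $u\in[0,1]^{n-1}$ and consider the curve $b(s)=f(u,s)$. Where $b'\ne0$, call $M_j(b,b')/|b'|_1$ its *density*. By (4), the density lies in one of polynomially many ranges
$$[0,1/R],\quad(1/R,2/R],\quad(2/R,4/R],\quad\dots$$

First, cut $[0,1]$ at its endpoints, at the points near which $b$ is not $C^1$, and at the points where the sign vector of $b'$ or the range of the density is not locally constant. By (S3), there are polynomially many cuts. On each resulting open interval all coordinates of $b$ are monotone, so $\ell_1$-length along the curve equals $\ell_1$-distance.

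Second, cut each interval on which $b$ is not constant into $\kappa$ parts of equal $\ell_1$-length. The new cuts are defined by a first-order formula that uses the one-sided limits of $b$ at the ends of the interval.

On an interval in the first density range, the integral of $M_j(b,b')$ is at most $2(4d+1)$, and each part contributes at most $2(4d+1)/\kappa$. On any other interval the density varies by a factor of at most $2$. Each part then carries at most a fraction $2/\kappa$ of the integral bounded in Lemma 2.2. So we can choose $\kappa\le\mathrm{poly}$, independent of $u$, such that the integral over every part is at most $\eta_0/\Gamma$.

By Lemma 2.1(c), the function $A_j\circ b$ is locally Lipschitz on each part. By the same lemma and Theorem 2.1, $|(A_j\circ b)'|\le\Gamma M_j(b,b')$ almost everywhere. Hence $A_j\circ b$ varies by at most $\eta_0$ on each part. An interval on which $b$ is constant counts as one part.

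List the cuts and the midpoints of the parts as $s_1(u),\dots,s_P(u)$, repeating entries so that $P\le\mathrm{poly}$ does not depend on $u$. By (S1) and (S3), the maps $f_i(u)=f(u,s_i(u))$ are succinct. Define $\pi_f(u,s)=\pi_{f_i}(u)$, where $i$ is the first index for which $s_i(u)$ is the cut $s$ itself or the midpoint of the part containing $s$. This proves the claim. The recursion has constant depth, so it takes polynomial time in total.

Apply the claim to an affine bijection $[0,1]^{4d+1}\to Q$. Then round the values of $\pi_f$ to rational tasks. By Lemma 2.1(c), polynomially many bits keep the additional error below $\eta_0$. $\Box$

## 4 Discrete loads

We approximate each $A_j$ by a function that stores one number per Steiner point. At the last level, the obstacles matter only through the initial state.

**Lemma 4.1.** *For a rational task $b$ of polynomial bit size, we can compute in $\mathrm{poly}$ time a rational number $D_J(b)$ within $3\eta$ of $A_J(b)$. If $A_J(b)<3$, we can also compute a piecewise quadratic trajectory for $b$ with load at most $A_J(b)+\eta$.*

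**Proof:** Put $r=2^{-J}$, and let $\sigma$ be the larger of the last two terms of the load at the initial state. If $\sigma\ge3$, then $A_J(b)=3$. Otherwise, by (1), these two terms change by at most $\eta$ along any trajectory for $b$ with $|a|\le4$. Thus $A_J(b)$ is within $\eta$ of $\min\{3,\max(\alpha,\sigma)\}$, where $\alpha$ is the least value of $\operatorname{ess\,sup}|a|$ subject to
$$\int_0^ra(t)\,dt=v^+-v^-,\qquad\int_0^r(r-t)\,a(t)\,dt=x^+-x^--rv^-.$$

Replace an optimal $a$ by its averages over $n$ equal subintervals, with $n$ even. This preserves the first integral and changes the second by at most $\alpha r^2/n$. We restore the second integral by adding a vector of norm at most $4\alpha/n$ on the first half of $[0,r]$ and subtracting it on the second half.

It therefore suffices to optimize over step functions with $n=O(1/\eta)$ steps. Approximating the unit ball by a rational polytope with polynomially many facets turns this into a linear program. Its solution satisfies $|a|\le(1+\eta/3)\alpha$. Together with an $\eta$-approximation of $\sigma$, it gives both assertions. $\Box$

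For $j=J,J-1,\dots,0$, we define the *discrete load*
$$\tilde A_j(b)=\begin{cases}D_j(\pi_j(b))&\text{if }b\in Q,\\3&\text{otherwise,}\end{cases}$$
where, for $j<J$,
$$D_j(b)=\min_z\max\{\tilde A_{j+1}(b_z^-),\tilde A_{j+1}(b_z^+)\}.\tag{12}$$

**Theorem 4.1.** *All functions $\tilde A_j$ can be computed in $\mathrm{poly}$ time. They satisfy $|\tilde A_j-A_j|\le\bar\eta$, where $\bar\eta=(J+4)\eta$.*

**Proof:** At level $J$ the error is at most $4\eta$, by Lemmas 3.1 and 4.1. Taking minima and maxima does not increase a uniform error. So, by Lemma 2.1(d), $D_j$ approximates $A_j$ as well as $\tilde A_{j+1}$ approximates $A_{j+1}$. Composing with $\pi_j$ adds at most $\eta$.

To evaluate (12) at a Steiner point, we go through the polynomially many values $\gamma$ of $\tilde A_{j+1}$. For each, we test by (S1) whether some $z$ makes both terms at most $\gamma$. The description of $\tilde A_j$ consists of $\pi_j$, which is constructed independently of the other levels, and a table of numbers, each equal to $3$ or copied from level $J$. Hence the descriptions do not grow from one level to the next. $\Box$

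The load is a maximum over time, so errors made on disjoint time intervals do not add up. This is why $2^J$ pieces cost only $O(J)$ rounding errors.

## 5 An algorithm for computing trajectories

### 5.1 General structure of the algorithm

Let $b^*$ be the task of level $0$ given by the prescribed states at times $0$ and $1$.

> **ALGORITHM:** Trajectory$(F,V,\delta,b^*,\varepsilon)$
>
> *Preprocessing.* Compute $\tilde A_J,\dots,\tilde A_0$. If $\tilde A_0(b^*)>1+\bar\eta$, report failure.
>
> *Query at time $t$.*
>
> 1. Set $b=b^*$.
> 2. For $j=0,\dots,J-1$:
>    - find a state $z$ that attains the minimum in (12), by a fixed deterministic procedure;
>    - round $z$ to a fixed dyadic grid, fine enough that $A_{j+1}(b_z^\pm)$ change by at most $\eta$;
>    - replace $b$ by $b_z^-$ if $t$ precedes the middle time, and by $b_z^+$ otherwise.
> 3. Compute the trajectory of Lemma 4.1 for $b$, and evaluate it at $t$.

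**Theorem 5.1.** *In $\mathrm{poly}$ time, the algorithm either computes a trajectory for $b^*$ of load at most $1+\varepsilon$, or correctly reports that no trajectory for $b^*$ has load at most $1$.*

**Proof:** By Theorem 4.1, failure implies $A_0(b^*)>1$. Otherwise $A_0(b^*)\le1+2\bar\eta$.

The state chosen at the middle of a dyadic interval depends on that interval only, and not on the query time. So all queries refer to one trajectory, whose $2^J$ portions agree in position and velocity at their common endpoints. By Lemma 2.1(d) and Theorem 4.1, each iteration of Step 2 gives
$$A_{j+1}(b_z^\pm)\le A_j(b)+2\bar\eta+\eta.$$
By Lemma 4.1, every portion therefore has load at most $1+3(J+1)\bar\eta\le1+\varepsilon$.

By Lemma 2.1(c), the grid can have spacing $2^{-\mathrm{poly}}$. All states then have polynomial bit size, and each iteration takes $\mathrm{poly}$ time by (S1). $\Box$

The tolerance $\delta$ is written in binary, so the running time is polynomial in $\log(1/\delta)$.

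### 5.2 Minimizing the duration

We return to the problem of Section 1.2. For a rational $m>0$, let $W_m$ be the set of points whose Euclidean ball of radius $m$ lies in $W$. This set is compact and succinct. A trajectory has *margin* $m$ if it stays in $W_m$. Let $T_m$ be the optimal duration among admissible trajectories with margin $m$.

**Theorem 5.2.** *For any compact semi-algebraic $W$, we can either compute an admissible trajectory with margin $(1-\varepsilon)m$ and duration at most $(1+\varepsilon)T_m$, or correctly report that no admissible trajectory has margin $m$. The time is polynomial in $1/\varepsilon$ and the bit size of the input, including that of $m$.*

**Proof:** If $x_s$ and $x_g$ are not connected in $W_m$, we report this. Otherwise, put $T_0=|x_g-x_s|_\infty/v_{\max}\le T_m$, and try $T=(1+\varepsilon)^iT_0$ for $i=0,1,\dots$

For each $T$, take $T$ as the unit of time and $a_{\max}T^2$ as the unit of length. Apply Theorem 5.1 with $F=[0,1]\times W_m$ and $\delta=\varepsilon m/2$, both expressed in these units, and with both end states at rest.

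Every $T\ge T_m$ succeeds, because the body can wait at the goal. So the first success has $T\le(1+\varepsilon)T_m$. Its trajectory stays within $\sqrt2\,\delta<\varepsilon m$ of $W_m$. Slowing it down by the factor $1+\varepsilon$ restores both dynamic bounds and gives duration at most $(1+\varepsilon)^2T_m$.

It remains to bound the number of trials. By (S4), $W_m$ contains a path of length $2^{\mathrm{poly}}$ from $x_s$ to $x_g$. Inscribe in it a polygon with $2^{\mathrm{poly}}$ sides, each of length at most $\varepsilon m/2$, and stop at every vertex. This takes time $2^{\mathrm{poly}}$ and has load at most $1$. Hence a success occurs after $\mathrm{poly}$ trials. Running the procedure with $\varepsilon/3$ in place of $\varepsilon$ proves the theorem. $\Box$

### 5.3 Removing the margin and the main result

**Definition 5.1.** A vector $u$ with $|u|_2\le1$ is *$\rho$-inward* at $p\in W$ if $x+su'\in W$ whenever
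$$x\in W,\qquad|x-p|_2\le\rho,\qquad|u'-u|_2\le\rho,\qquad0\le s\le\rho.$$
We call $W$ a *Lipschitz domain* if, for some $\rho\in(0,1]$, every point of $W$ has a $\rho$-inward vector.

This is the epi-Lipschitz condition of Rockafellar [22]. By compactness, it holds if, near each boundary point and in suitable coordinates, $W$ is the region above the graph of a Lipschitz function. Examples are:

- a simple polygon with pairwise disjoint polygonal holes in its interior;
- a box in $\mathbb R^d$ with pairwise disjoint convex or smooth obstacles in its interior.

The number $\rho$ need not be given, and the obstacles may be exponentially sharp or exponentially close to each other.

**Lemma 5.1.** *Let $W$ be a Lipschitz domain. In $\mathrm{poly}$ time we can compute a rational $m>0$ and rational points $x_s',x_g'$ with the following properties.*

*(a) The segments $x_sx_s'$ and $x_g'x_g$ can be traversed admissibly, from rest to rest, in total time at most $\varepsilon T^*$.*

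*(b) If $T^*<\infty$, some admissible trajectory with margin $m$ leads from rest at $x_s'$ to rest at $x_g'$ in time at most $(1+\varepsilon)T^*$.*

**Proof:** The values of $\rho$ for which Definition 5.1 holds form a succinct interval with left endpoint $0$. So we can compute such a rational value with $2^{-\mathrm{poly}}\le\rho<|x_g-x_s|_2$. After halving $\rho$, we can also compute rational $\rho$-inward vectors $u_s$ at $x_s$ and $u_g$ at $x_g$.

Take a smooth partition of unity $(\psi_i)$ associated with a cubical grid, with supports of diameter at most $\rho/2$ and bounded overlap. Its first and second derivatives are $O(\rho^{-1})$ and $O(\rho^{-2})$. For each support that meets $W$, choose a point $p_i$ of $W$ in it and a $\rho$-inward vector $u_i$ at $p_i$. Choose $(x_s,u_s)$ if the support contains $x_s$, and $(x_g,u_g)$ if it contains $x_g$. The field $Y=\sum\psi_iu_i$ is used only in the analysis.

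Let $x\in W$, $0<s\le\rho/4$, and $|e|_2\le\rho$. We reach the point $x+s(Y(x)+e)$ from $x$ by adding the nonzero vectors among $s\psi_i(x)(u_i+e)$ one at a time. Before each addition, the current point is within $\rho/2+2s\le\rho$ of $p_i$. So each addition keeps it in $W$. It follows that $x+sY(x)\in W_{s\rho}$.

Apply the map $x\mapsto x+sY(x)$ to an optimal trajectory. It remains at rest at both ends. Its velocity changes by $O(sv_{\max}/\rho)$, and its acceleration changes by $O(sa_{\max}/\rho+sv_{\max}^2/\rho^2)$. Choose a rational $s\ge2^{-\mathrm{poly}}$ for which these changes are at most $\varepsilon v_{\max}$ and $\varepsilon a_{\max}$. Slowing down by the factor $1+\varepsilon$ proves (b), with
$$m=s\rho,\qquad x_s'=x_s+su_s,\qquad x_g'=x_g+su_g.$$

The two segments in (a) lie in $W$ and have length at most $s$. They can be traversed in time $O(\sqrt{s/a_{\max}}+s/v_{\max})$. Since $T^*\ge|x_g-x_s|_\infty/v_{\max}\ge2^{-\mathrm{poly}}$, we can choose $s$ so that (a) holds too. $\Box$

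We apply Theorem 5.2 to $x_s'$, $x_g'$, and $m$, and attach the two segments. The result is admissible, and its duration is at most $((1+\varepsilon)^2+\varepsilon)T^*\le(1+4\varepsilon)T^*$. If Theorem 5.2 reports failure, then $T^*=\infty$ by Lemma 5.1(b). Replacing $\varepsilon$ by $\varepsilon/4$ gives the main result.

**Theorem 5.3.** *Fix $d$. Let $W\subset\mathbb R^d$ be a compact semi-algebraic Lipschitz domain, and let velocity and acceleration be bounded in the Euclidean norm or in the maximum norm. A deterministic algorithm computes an admissible trajectory from rest at $x_s$ to rest at $x_g$ of duration at most $(1+\varepsilon)T^*$, or reports that no admissible trajectory exists. Its running time is polynomial in $1/\varepsilon$ and the bit size of the input.*

## 6 Conclusions

In Lipschitz domains of fixed dimension, time-optimal motion of a point mass can be approximated in polynomial time without any safety margin. Several questions remain open.

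The exponent of our running time is very large, even for $d=2$, and the algorithm is not practical. It would be useful to find explicit Steiner points for polygons, and to know whether polynomially many quadratic pieces always suffice in polyhedral domains.

For free spaces that are not Lipschitz, and for moving obstacles, we need a tolerance $\delta$, although only $\log(1/\delta)$ enters the running time. We do not know whether it can be removed. We have not treated the speed-dependent margins of [14] or nonlinear dynamics. Our results also leave open the complexity of the exact planar problem.

## A Appendix

### A.1 Proof of Proposition 2.1

The assignments whose increments lie in the sets $H^c\lambda K_\omega$ form a compact set, and each constraint is a closed condition. So we may assume that there are finitely many constraints.

We write $\omega\preceq\nu$ if $\omega$ belongs to the subtree of $\nu$. For $f\in E^*$, put $h_\omega(f)=\max_{p\in K_\omega}f(p)$. This is a seminorm, and $h_\omega\le h_\nu$ whenever $\omega\preceq\nu$.

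A *flow below $\nu$* is a vector $\alpha$ of real coefficients $\alpha_g$, one for each constraint $g$ in the subtree of $\nu$. It is *$n$-sparse* if at most $n$ coefficients are nonzero. Let $f_\omega(\alpha)$ be the sum of $\alpha_gg$ over the constraints in the subtree of $\omega$. The *value* of the flow is $f(\alpha)=f_\nu(\alpha)$, and its *cost* at $\nu$ is the norm
$$\|\alpha\|_\nu=\sum_g|\alpha_g|+\sum_{\omega\preceq\nu}h_\omega(f_\omega(\alpha)).$$

**Claim A.1.** *There are $k_0$ and $c$, depending only on $D$, such that every flow below the root has the same value as a $k_0$-sparse flow of at most $H^c$ times its cost.*

We first deduce the proposition. Fix a set of constraints. Consider the vectors with coordinates $g(p_\omega-p_*)+e_g$, where $g$ runs over this set, $\omega$ is the leaf of $g$, each increment lies in the set $K$ of its node, and $|e_g|\le1$. They form a compact convex symmetric set with support function $\|\cdot\|_{\mathrm{root}}$. The constraints can be $\lambda$-satisfied exactly when the vector $(g(p_*))_g$ lies in $\lambda$ times this set. By separation, this is equivalent to
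$$|f(\alpha)(p_*)|\le\lambda\|\alpha\|_{\mathrm{root}}\tag{13}$$
for all flows supported on these constraints. The hypothesis gives (13) for all $k_0$-sparse flows. By Claim A.1, it holds for all flows with $H^c\lambda$ in place of $\lambda$. This is the proposition.

**Proof of Claim A.1:** We use two observations. First, if $\alpha$ is a flow below $\omega\preceq\nu$, then
$$\|\alpha\|_\nu\le\|\alpha\|_\omega+H\,h_\nu(f(\alpha)).\tag{14}$$
Second, let $f_1,\dots,f_n\in E^*$ have nonnegative weights $\tau_1,\dots,\tau_n$. Then $\sum f_l=\sum a_lf_l$ for some $a_l\ge0$, at most $D$ of them nonzero, with $\sum a_l\tau_l\le\sum\tau_l$. Indeed, take a basic optimal solution of the corresponding linear program. We call this operation *pruning*.

A subspace $U\subset E^*$ is *$(n,C)$-cheap* at $\omega$ if every $f\in U$ is the value of an $n$-sparse flow below $\omega$ of cost at most $Ch_\omega(f)$. By (14), $U$ is then $(n,C+H)$-cheap at every ancestor of $\omega$.

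For $i=0,\dots,D+1$, we construct numbers $n_i,n_i'$ depending only on $D$, and numbers $C_i,C_i'\le H^{O(1)}$, with the following property.

> $(\ast_i)$ If no node in the subtree of $\nu$ has an $(n_i,C_i)$-cheap subspace of dimension $i$, then every flow below $\nu$ has the same value as an $n_i'$-sparse flow below $\nu$ of at most $C_i'$ times its cost.

The zero subspace is always cheap, so $(\ast_0)$ holds vacuously with all four numbers equal to $1$. The hypothesis of $(\ast_{D+1})$ always holds, so $(\ast_{D+1})$ proves the claim.

Assume $(\ast_i)$, and put
$$C=C_i+H,\qquad\gamma=\frac1{2H(C+1)},\qquad n=D\max(n_i,n_i'),$$
$$n_{i+1}=n+n_i,\qquad C_{i+1}=\frac{C+1}{\gamma}+C+H.$$
Let $\nu$ satisfy the hypothesis of $(\ast_{i+1})$, and let $\alpha$ be a flow below $\nu$.

Call a node $\omega\preceq\nu$ *rich* if some node of its subtree has an $(n_i,C_i)$-cheap subspace of dimension $i$, and *poor* otherwise. If $\nu$ is poor, then $(\ast_i)$ applies. So let $\nu$ be rich. The rich nodes form a connected subtree containing $\nu$. Each rich node $\omega$ has an $(n_i,C)$-cheap subspace $U_\omega$ of dimension $i$.

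We process the rich nodes from the bottom up, and define for each a functional $u_\omega\in U_\omega$. Let $F_\omega$ be the sum of the following terms:

- $u_{\omega'}$ for each rich child $\omega'$. This is the value of an $n_i$-sparse flow of cost at most $Ch_{\omega'}(u_{\omega'})$ at $\omega'$.
- $f_{\omega'}(\alpha)$ for each poor child $\omega'$. By $(\ast_i)$, this is the value of an $n_i'$-sparse flow whose cost at $\omega'$ is at most $C_i'$ times that of the restriction of $\alpha$.
- $\alpha_gg$ for each constraint $g$ at $\omega$, if $\omega$ is a leaf. We give this term the cost $|\alpha_g|$.

Let $\tau_\omega$ be the sum of these cost bounds and $h_\omega(F_\omega)$. By pruning, $F_\omega$ is the value of an $n$-sparse flow of cost at most $\tau_\omega$ at $\omega$.

For $u\in U_\omega$, we have $h_\omega(u)\le\tau_\omega+h_\nu(F_\omega-u)$. Subtracting a cheap flow for $u$ and using (14), we see that $F_\omega-u$ is the value of an $n_{i+1}$-sparse flow whose cost at $\nu$ is at most
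$$(C+1)\tau_\omega+(C+H)\,h_\nu(F_\omega-u).\tag{15}$$

Suppose that $h_\nu(F_\omega-u)>\gamma\tau_\omega$ for every $u\in U_\omega$. Then $F_\omega\notin U_\omega$. Every element of the $(i+1)$-dimensional space $U_\omega+\mathbb RF_\omega$ either lies in $U_\omega$ or is a multiple of some $F_\omega-u$. By (14) and (15), this space is $(n_{i+1},C_{i+1})$-cheap at $\nu$, contrary to the hypothesis. Hence we can choose $u_\omega\in U_\omega$ so that the *residue* $R_\omega=F_\omega-u_\omega$ satisfies
$$h_\nu(R_\omega)\le\gamma\tau_\omega.\tag{16}$$

From now on, sums run over rich nodes. By induction from the bottom,
$$f_\omega(\alpha)=F_\omega+\sum_{\omega'\prec\omega}R_{\omega'}=u_\omega+\sum_{\omega'\preceq\omega}R_{\omega'}.\tag{17}$$
Let $\tau=\sum_\omega\tau_\omega$. Each node belongs to at most $H$ subtrees, and $h_\omega\le h_\nu$. So (16) and (17) show that both $\sum_\omega h_\omega(F_\omega)$ and $\sum_\omega h_\omega(u_\omega)$ are at most $\|\alpha\|_\nu+\gamma H\tau$.

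The subtrees of the poor children and the constraints at rich leaves account for disjoint parts of $\|\alpha\|_\nu$. The definition of $\tau_\omega$ therefore gives
$$\tau\le C_i'\|\alpha\|_\nu+(C+1)\big(\|\alpha\|_\nu+\gamma H\tau\big).$$
Since $(C+1)\gamma H=1/2$, we obtain $\tau\le2(C_i'+C+1)\|\alpha\|_\nu$.

Finally, (17) gives $f(\alpha)=u_\nu+\sum_\omega R_\omega$. The term $u_\nu$ is the value of an $n_i$-sparse flow of cost at most $C(\|\alpha\|_\nu+\gamma H\tau)$. By (15) and (16), each $R_\omega$ is the value of an $n_{i+1}$-sparse flow of cost at most $(C+2)\tau_\omega$. These costs add up to $H^{O(1)}\|\alpha\|_\nu$. One more pruning proves $(\ast_{i+1})$, with $n_{i+1}'=Dn_{i+1}$ and a suitable $C_{i+1}'\ge C_i'$. $\Box$
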